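\documentclass[reqno,a4paper,10pt]{amsart}
\usepackage{amssymb,mathrsfs,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Po}{\mathbf P_{g_0}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Div}{div}
\let\epsilon\varepsilon
\allowdisplaybreaks

\begin{document}

\title[Long-time existence and bubbling of the $Q$-curvature flow]{Long-time existence and bubbling of the $Q$-curvature flow for arbitrary total curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(M,g_0)$ be a closed manifold of even dimension, with critical GJMS operator $\Po$ and total $Q$-curvature $\kappa$, and let $\Lambda$ be the total $Q$-curvature of the round sphere. Brendle showed that the $Q$-curvature flow is global and convergent if $\Po$ is non-negative with trivial kernel and $\kappa<\Lambda$. We study the flow without these hypotheses. First, we prove that the normalized flow is global for all initial metrics in the conformal class if and only if
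\[
\Po\geqslant0\quad\text{and}\quad\int_MQ_{g_0}\varphi\,d\mu_{g_0}\geqslant\kappa\max_M\varphi\quad\text{for all }\varphi\in\ker\Po .
\]
Thus large total curvature alone never causes a finite-time singularity, while a negative eigenvalue always does for some initial metrics. Next, let $\Po$ be non-negative with trivial kernel and let $\kappa$ not be a positive integer multiple of $\Lambda$. We prove that each flow line either converges smoothly or concentrates, at an exponential rate, at fewer than $\kappa/\Lambda$ fixed points. This bound is sharp, and the concentration sets are dense among all the configurations that it allows.
\end{abstract}

\maketitle

\section{Introduction}

A conformal metric of prescribed curvature can be sought as the limit of a parabolic flow. For any such flow one wants to know whether it exists for all time, and how it degenerates when it does not converge. For the $Q$-curvature flow, which has no maximum principle, the known answers rely on a lower bound for the energy. This paper treats both questions when no such bound is available.

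\subsection{Brendle's result for the $Q$-curvature flow}

Let $(M,g_0)$ be a closed connected Riemannian manifold of even dimension $n$. The critical GJMS operator $\Po$ of \cite{GJMS} is self-adjoint, has leading part $(-\Delta_{g_0})^{n/2}$, and annihilates constants. For $n=4$ it is the Paneitz operator. The $Q$-curvature of $g=e^{2u}g_0$ is
\[
Q_g=e^{-nu}(\Po u+Q_{g_0}).
\]
Hence $\kappa=\int_MQ_g\,d\mu_g$ depends only on the conformal class. Its value on the round sphere is $\Lambda=(n-1)!\vol(\mathbb S^n)$, which is $16\pi^2$ for $n=4$. We write $\Lambda\mathbb N=\{\Lambda,2\Lambda,\dots\}$.

Given a smooth function $f>0$, the $Q$-curvature flow is the evolution of $g=e^{2u}g_0$ by
\begin{equation}\label{flow}
\frac{\partial u}{\partial t}=\alpha(t)f-Q_g,\qquad\alpha(t)=\frac{\kappa}{\int_Mf\,d\mu_g}.
\end{equation}
It preserves the volume and decreases the energy
\[
\mathscr E(u)=\frac n2\int_Mu\Po u\,d\mu_{g_0}+n\int_MQ_{g_0}u\,d\mu_{g_0}-\kappa\log\int_Mfe^{nu}\,d\mu_{g_0}.
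\]
By standard parabolic theory, each smooth initial metric generates a unique smooth solution on a maximal interval $[0,T_{\max})$, depending continuously on the initial metric. The solution is \emph{global} if $T_{\max}=+\infty$. The usual hypothesis on the operator is
\begin{equation}\label{P}
\Po\geqslant0\quad\text{and}\quad\ker\Po=\{\text{constants}\}.\tag{P}
\end{equation}

\begin{theorem}[see Brendle \cite{Bre03}]\label{Brendle}
If \eqref{P} holds and $\kappa<\Lambda$, then each solution of \eqref{flow} is global and converges smoothly to a metric whose $Q$-curvature is a constant multiple of $f$.
\end{theorem}

The borderline value $\kappa=\Lambda$, at which the energy is still bounded below, was studied on the sphere by Brendle \cite{Bre06} and Malchiodi--Struwe \cite{MS}, and on general manifolds by Bi--Li \cite{BL}.

\subsection{Earlier results on the loss of compactness}

To allow $f$ to change sign, Ng\^o and Zhang \cite{NZ17} introduced the variant
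\begin{equation}\label{flowNZ}
\frac{\partial u}{\partial t}=\alpha(t)f-Q_g,\qquad\alpha(t)=\frac{\int_MfQ_g\,d\mu_g}{\int_Mf^2\,d\mu_g},\qquad\int_Mf\,d\mu_{g(0)}=\kappa .
\end{equation}
Their results require $\kappa<\Lambda$, or else additional conditions. In \cite{NZ19}, following Struwe \cite{Str}, they showed for $n=4$ and $\kappa=0$ that a \emph{family} of such flows forms bubbles as the function $f$ degenerates. Each flow line in that family subconverges.

A \emph{single} flow line can lose compactness when $\kappa>\Lambda$ or when $\Po$ has a negative eigenvalue, since $\mathscr E$ is then unbounded below. In this range the static problem was solved by Djadli--Malchiodi \cite{DM} and Ndiaye \cite{Ndi}, for trivial kernel and $\kappa\notin\Lambda\mathbb N$. For the flow, the closest result is the following.

\begin{theorem}[see Fardoun--Regbaoui \cite{FR18}]
Let $n=4$, let $f$ be constant, and assume \eqref{P}. A solution of \eqref{flow} whose energy stays bounded below is global, and it converges if $\kappa\notin\Lambda\mathbb N$.
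\end{theorem}

The same paper gives initial metrics for which the flow blows up, but does not decide whether this takes finite or infinite time. In \cite{FR12} these authors considered a non-trivial kernel. They found finite-time singularities for $\kappa>0$ and constant $f$. For $\kappa<0$ and $\Po\geqslant0$ they proved convergence under a condition on nodal domains. As far as we know, no finite-time singularity has been found with trivial kernel, and the divergent flow lines for $\kappa>\Lambda$ have not been described.

\section{Main results}

After a scaling, $g_0$ and all solutions of \eqref{flow} have volume one. The set of conformal metrics of volume one carries the $C^\infty$ topology. Distances and balls always refer to $g_0$.

\subsection{Long-time existence and finite-time singularities}

Our first result characterizes long-time existence. For constant $f$ it makes no assumption on $(M,g_0)$.

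\begin{theorem}\label{main1}
Suppose that $f$ is constant or that $\ker\Po$ consists of constants. Then all solutions of \eqref{flow} are global if and only if $\Po\geqslant0$ and
\begin{equation}\label{K}
\int_MQ_{g_0}\varphi\,d\mu_{g_0}\geqslant\kappa\max_M\varphi\qquad\text{for all }\varphi\in\ker\Po .
\end{equation}
In particular, under \eqref{P} the flow is global for every $f>0$, every initial metric, and every value of $\kappa$.
\end{theorem}

For $\kappa>0$, condition \eqref{K} says that the kernel is trivial. For $\kappa=0$ it says that the conformal class contains a $Q$-flat metric. For $\kappa<0$ it says that each $\varphi\in\ker\Po$ orthogonal to $Q_{g_0}$ has a zero.

The singularities caused by a negative eigenvalue are stable, and often generic.

\begin{theorem}\label{main2}
Suppose that $\Po$ has a negative eigenvalue.
\begin{enumerate}[label=\rm(\roman*)]
\item For each $f>0$ and $\tau>0$, there is a non-empty open set of initial metrics for which $T_{\max}<\tau$.
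\item If $f$ is constant, $\kappa\geqslant0$, and $\ker\Po$ consists of constants, then $T_{\max}<+\infty$ on an open and dense set of initial metrics.
\end{enumerate}
\end{theorem}

\begin{remark}
Part (i) applies to some conformal class on every closed $4$-manifold. Indeed, choose $g_0$ to contain a product $\mathbb S^3\times[0,\ell]$, where $\mathbb S^3$ has a Berger metric of scalar curvature $R<0$. For $u\in C^\infty_c(0,\ell)$, the Paneitz form is a positive multiple of $\int_0^\ell\big((u'')^2+\frac23R(u')^2\big)$. This takes negative values when $\ell$ is large.
\end{remark}

The method also gives long-time existence of \eqref{flowNZ} with no upper bound on $\kappa$.

\begin{theorem}\label{main3}
Assume \eqref{P} and $\kappa>0$, and let $f$ be smooth and possibly sign-changing. Then every solution of \eqref{flowNZ} is global.
\end{theorem}

\subsection{Bubbling metrics along a single flow line}

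We now describe the solutions given by Theorem \ref{main1} as $t\to+\infty$.

\begin{theorem}\label{main4}
Assume \eqref{P}, let $f>0$, and let $g(t)=e^{2u(t)}g_0$ solve \eqref{flow}. Exactly one of the following holds.
\begin{enumerate}[label=\rm(\alph*)]
\item The metrics $g(t)$ converge smoothly to a metric whose $Q$-curvature is a constant multiple of $f$.
\item We have $\kappa=N\Lambda$ for an integer $N\geqslant1$, and there are $t_j\to+\infty$ with $\|Q_g-\alpha f\|_{L^2(M,g)}\to0$ along $t_j$. Moreover, there are points $x_j^{(i)}$ and radii $r_j^{(i)}\to0$, $1\leqslant i\leqslant N$, with $d(x_j^{(i)},x_j^{(l)})/r_j^{(i)}\to+\infty$ for $i\ne l$, such that
\[
u\big(t_j,\exp_{x_j^{(i)}}(r_j^{(i)}z)\big)+\log r_j^{(i)}
\]
converges locally uniformly on $\mathbf R^n$ to the conformal factor of a round sphere. The volumes of these $N$ spheres add up to one.
\item There are a finite set $S\subset M$ with
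\[
1\leqslant\#S<\kappa/\Lambda
\]
and constants $c,C>0$ with the following properties.
\begin{enumerate}[label=\rm(c\arabic*)]
\item For large $t$, we have $-Ct\leqslant\mathscr E(u(t))\leqslant-ct$ and $\|Q_g-\alpha f\|_{L^2(M,g)}\geqslant c$.
\item For each neighborhood $U$ of $S$, we have $\vol(M\setminus U,g(t))\leqslant e^{-ct}$ for large $t$. For each $p\in S$ and $r>0$, we have $\limsup_{t\to+\infty}\vol(B_r(p),g(t))\geqslant c$.
\item For large $t$, all but $e^{-ct}$ of the volume of $g(t)$ lies in at most $C$ balls of radius $e^{-ct}$, while each ball of radius $e^{-Ct}$ has $g(t)$-volume at most $e^{-ct}$.
\end{enumerate}
\end{enumerate}
\end{theorem}

In case (c) we call $S$ the \emph{bubbling set}. By (c2), it is given by
\begin{equation}\label{defS}
S=\Big\{p\in M:\limsup_{t\to+\infty}\vol(B_r(p),g(t))>0\text{ for all }r>0\Big\}.
\end{equation}
It does not depend on a choice of a sequence of times. In \cite{NZ19} the bubbles form at maximum points of the limiting prescribed function. Here the only constraint is on their number, in the following sense.

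\begin{theorem}\label{main5}
Assume \eqref{P}, $f>0$, $\kappa>\Lambda$, and $\kappa\notin\Lambda\mathbb N$.
\begin{enumerate}[label=\rm(\roman*)]
\item Case {\rm(c)} occurs for an open set of initial metrics, which contains all metrics of sufficiently negative energy. On this set, $S$ is an upper semicontinuous function of the initial metric.
\item Each set of $N$ points of $M$ with $1\leqslant N<\kappa/\Lambda$ is a Hausdorff limit of bubbling sets. In particular, the bound on $\#S$ is sharp.
\item If $\kappa<2\Lambda$, then for each $p\in M$ there is a flow line with $S=\{p\}$.
\end{enumerate}
\end{theorem}

\begin{remark}
Let $\Lambda<\kappa<2\Lambda$. Since $Q_g\,d\mu_g=\alpha f\,d\mu_g-\frac1n\partial_t\,d\mu_g$, each divergent flow line satisfies
\[
d\mu_{g(t)}\rightharpoonup\delta_p,\qquad\int_t^{t+1}\big(Q_{g(s)}\,d\mu_{g(s)}\big)\,ds\rightharpoonup\kappa\,\delta_p
\]
for some $p$. So the concentrated curvature is not a multiple of $\Lambda$, in contrast with the static quantization theorems of \cite{DR,Mal,Mar}. We do not identify the rescaled profile in case (c).

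For an example, take a product of hyperbolic surfaces of genus $2$ and $3$ with first eigenvalues above $2/3$, such as the Bolza and Klein surfaces. Then $\Po=\Delta^2+\frac23\Delta$ satisfies \eqref{P}, and $\kappa=\frac43\Lambda$.
\end{remark}

The main new ingredient is Lemma \ref{speed}. We differentiate the volume form along a vector field and measure the result in $H^{-n/2}$. The leading term then has a good sign, whatever the value of $\kappa$. It follows that the scale of concentration shrinks at most exponentially, and this replaces the maximum principle. Vector fields that vanish near the bubbles show further that volume cannot return to a region it has left.

The use of a negative Sobolev norm goes back to Brezis's treatment of nonlinear diffusion in $H^{-1}$ \cite{Brz}. We also use a logarithmic interpolation of Brezis--Gallou\"et type \cite{BG}, the Brezis--Merle argument \cite{BM}, and a form of the improved Adams inequality of \cite{DM}. The proof of Theorem \ref{main2}(i) is in the spirit of Levine's negative energy method \cite{Lev}.

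\tableofcontents

\section{Notations and preliminaries}

Put $m=n/2$. Integrals are over $M$ and with respect to $d\mu_{g_0}$ unless indicated otherwise, and $\overline h=\int h$. We set
\[
v=nu,\quad\rho=e^v,\quad L=\frac2\Lambda\Po,\quad q=\frac{2n}\Lambda Q_{g_0},\quad b=\frac{2n}\Lambda\alpha f,\quad\beta=\int q=\frac{2n\kappa}\Lambda,
\]
and take $\Lambda t/2$ as the new time. Both \eqref{flow} and \eqref{flowNZ} become
\begin{equation}\label{eq}
\rho_t=-Lv-q+b\rho .
\end{equation}
Except in Subsection \ref{subsecNZ} we deal with \eqref{flow}. Then $\int\rho=1$, and $b=\beta f/\int f\rho$ is bounded in each $C^k(M)$ by a constant independent of the solution. Define
\[
E(v)=\frac12\int vLv+\int qv-\beta\log\int f\rho,\qquad I(v)=\int\rho^{-1}(Lv+q-b\rho)^2 .
\]
These are positive constant multiples of $\mathscr E(u)$ and $\|Q_g-\alpha f\|^2_{L^2(M,g)}$. Along the flow,
\begin{equation}\label{dE}
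\frac{dE}{dt}=-I=-\int\rho v_t^2 .
\end{equation}
Jensen's inequality gives $\overline v\leqslant0\leqslant\int\rho v$. It also gives, for any bounded probability density $\psi$,
\begin{equation}\label{entropy}
\int\psi h\leqslant\int\psi\log\psi+\log\int e^h .
\end{equation}

We shall use the Trudinger--Adams inequality \cite{Ada} in the forms
\begin{equation}\label{trudinger}
\int\exp\big(ch^2/\|h\|_{H^m}^2\big)\leqslant C,\qquad\log\int e^h\leqslant C\big(1+\|h\|_{H^m}^2\big).
\end{equation}
Applying \eqref{entropy} to multiples of $h$ and optimizing, we get
\begin{equation}\label{dual}
\|\psi\|_{H^{-m}}^2\leqslant C\Big(1+\int\psi\log\psi\Big).
\end{equation}

Let $\Pi$ be the $L^2$ projection onto $\ker L$. Let $G$ be the inverse of $L$ on $(\ker L)^\perp$, extended by zero on $\ker L$. Since $L$ has only finitely many non-positive eigenvalues,
\begin{equation}\label{Gform}
c\|\psi\|_{H^{-m}}^2-C\|\psi\|_{L^1}^2\leqslant\int\psi G\psi\leqslant C\|\psi\|_{H^{-m}}^2 .
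\end{equation}
When $L\geqslant0$ we write
\[
[h]^2=\int hLh,\qquad\|\psi\|_*^2=\int\psi G\psi .
\]
Then $[h]$ is equivalent to $\|h-\Pi h\|_{H^m}$, and $\|\psi\|_*$ is equivalent to $\|\psi-\Pi\psi\|_{H^{-m}}$.

Under \eqref{P} we have two more facts; see \cite{CY} for $n=4$ and \cite{Bre03,Ndi} in general. The sharp Adams inequality reads
\begin{equation}\label{adams}
\log\int e^{h-\overline h}\leqslant\frac1{4n}[h]^2+C.
\end{equation}
The kernel of $G$ is smooth off the diagonal, and
\begin{equation}\label{green}
|G(x,y)+\log d(x,y)|\leqslant C,\qquad|\nabla_xG(x,y)|\leqslant C\,d(x,y)^{-1}.
\end{equation}

Finally, we fix finitely many smooth vector fields $X_l$ with $\sum_lX_l^2=\Delta_{g_0}$. One can take the gradients of the coordinate functions of an isometric embedding into a Euclidean space.

\begin{lemma}\label{interp}
For smooth $\psi$ and $R\geqslant2$, we have
\begin{align}
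\|\psi\|_{H^{-m}}&\leqslant C\sqrt{\log R}\,\|\psi\|_{L^1}+R^{-1}\|\psi\|_{H^{1-m}},\label{log}\\
\|\psi\|_{H^{1-m}}&\leqslant C\|\psi\|_{L^1}+C\sum_l\|\Div(\psi X_l)\|_{H^{-m}}.\label{div}
\end{align}
\end{lemma}

\begin{proof}
Let $(e_k)$ be an orthonormal basis with $(1-\Delta_{g_0})e_k=\lambda_k^2e_k$, $\lambda_k\geqslant1$. We use the norms $\|\psi\|_{H^s}^2=\sum\lambda_k^{2s}\psi_k^2$, where $\psi_k=\int\psi e_k$. The diagonal bound for the heat kernel gives $\sum_{\lambda_k\leqslant r}e_k(x)^2\leqslant Cr^n$, and so $\sum_{\lambda_k\leqslant r}\psi_k^2\leqslant Cr^n\|\psi\|_{L^1}^2$. Thus each dyadic range of $\lambda_k$ contributes at most $C\|\psi\|_{L^1}^2$ to $\|\psi\|_{H^{-m}}^2$. The terms with $\lambda_k>R$ contribute at most $R^{-2}\|\psi\|_{H^{1-m}}^2$. This proves \eqref{log}.

Any $h\in H^{m-1}$ can be written as $h=\overline h+\sum_lX_lh_l$, where $h_l=X_l\Delta_{g_0}^{-1}(h-\overline h)$ satisfies $\|h_l\|_{H^m}\leqslant C\|h\|_{H^{m-1}}$. Integrating $\int\psi h$ by parts gives \eqref{div}.
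\end{proof}

\section{Long-time existence}

In this section we prove Theorems \ref{main1}, \ref{main2}, and \ref{main3}.

\subsection{A continuation criterion}

A bound in $H^m$ implies bounds of all orders, as Brendle showed in \cite{Bre03}. We include a proof, since we need a version that is uniform in time.

\begin{lemma}\label{continuation}
Suppose that $\|v(t)\|_{H^m}\leqslant B$ on $[t_0,t_1)$, where $t_1\leqslant+\infty$, and that $I(t_0)\leqslant B$. Then $\|v(t)\|_{H^n}\leqslant C(B)$ on $[t_0,t_1)$, and $v(t)$ is bounded there in each $C^k(M)$. If $t_1<+\infty$, the solution extends past $t_1$.
\end{lemma}

\begin{proof}
Constants may depend on $B$. By \eqref{trudinger}, $\rho$ and $\rho^{-1}$ are bounded in each $L^p$ with $p<\infty$. Put $w=v_t$ and $W=\|w\|_{H^m}$. Differentiating \eqref{eq} in time gives
\begin{equation}\label{dI}
\frac{dI}{dt}=-2\int wLw-\int\rho w^3+2\int b\rho w^2+2\int b_t\rho w .
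\end{equation}
The last two terms are at most $CI$, because $|b_t|\leqslant C\sqrt I$. By G\aa rding's inequality and interpolation,
\[
\int wLw\geqslant cW^2-C\|w\|_{L^1}^2\geqslant cW^2-CI.
\]
For $s>0$, H\"older's inequality and \eqref{trudinger} give
\[
\int\rho|w|^3\leqslant sI+\|\rho\|_{L^4}\|w\|_{L^{12}}^3\vol(\{|w|>s\},g_0)^{1/2}\leqslant sI+CW^3e^{-cs^2/W^2}.
\]
Let $s$ be a large multiple of $W\sqrt{\log(e+W)}$. Then
\[
\frac{dI}{dt}\leqslant-cW^2+CIW\sqrt{\log(e+W)}+C(1+I)\leqslant C(1+I)^2\log(e+I),
\]
where the last step follows by treating $W\leqslant(e+I)^2$ and $W>(e+I)^2$ separately. Hence
\[
\frac d{dt}\log\log(e+I)\leqslant C(1+I).
\]
By \eqref{dE} we have $\int_{t_0}^{t_1}I\,dt\leqslant C$. So each $t$ is preceded, at distance at most one, by a time in $[t_0,t]$ at which $I\leqslant C$. Integrating from that time gives $I(t)\leqslant C$.

Now \eqref{eq} bounds $Lv$ in $L^{3/2}$, so $v$ is bounded in $W^{n,3/2}\subset L^\infty$. Therefore $v_t$ is bounded in $L^2$ and $v$ is bounded in $H^n$. By interpolation, $v$ is uniformly H\"older continuous in space and time. The remaining assertions follow from the Schauder estimates for $v_t=-e^{-v}Lv-e^{-v}q+b$.
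\end{proof}

\subsection{Bounds for the speed of concentration}

In this subsection we assume \eqref{P}. Constants depend only on $(M,g_0)$ and $f$.

\begin{lemma}\label{speed}
Let $v$ solve \eqref{eq}, let $X$ be a smooth time-independent vector field, and put $\sigma=\Div(\rho X)$. Then, for almost every $t$,
\[
\frac d{dt}\|\sigma\|_*\leqslant C|\alpha|\,\|\sigma\|_*+C\|X\|_{C^{2n}}\big(1+[v]+|\alpha|\,\|\rho\|_{H^{-m}}\big).
\]
\end{lemma}

\begin{proof}
We have $\sigma=\rho z$ with $z=Xv+\Div X$. Consider the operator
\[
R_Xh=L(Xh)-\Div\big((Lh)X\big)=[L,X]h-(\Div X)Lh .
\]
It has order at most $n$ and annihilates constants. Its coefficients are linear in the derivatives of $X$ of order at most $n$. Multiplication by a $C^m$ function is bounded on $H^{-m}$, so
\[
\|R_Xv\|_{H^{-m}}\leqslant C\|X\|_{C^{2n}}[v].
\]
Applying $\Div(\,\cdot\,X)$ to \eqref{eq}, we find $\sigma_t=-Lz+F$, where
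\[
F=b\sigma+(Xb)\rho+R_Xv+L(\Div X)-\Div(qX).
\]
Since $\int\sigma=0$, we have $LG\sigma=\sigma$. Therefore
\[
\frac12\frac d{dt}\|\sigma\|_*^2=\int\sigma_t\,G\sigma=-\int\rho z^2+\int F\,G\sigma\leqslant C\|\sigma\|_*\|F\|_{H^{-m}}.
\]
Estimating the five terms of $F$ in $H^{-m}$ proves the lemma.
\end{proof}

Along \eqref{flow} the function $\alpha$ is bounded. We measure the inverse of the scale of concentration by
\[
Y=e+\sum_l\|\Div(\rho X_l)\|_* .
\]

\begin{proposition}\label{global}
Assume \eqref{P}. Every solution of \eqref{flow} is global and satisfies
\begin{equation}\label{basic}
\|\rho\|_{H^{-m}}^2\leqslant C\log Y,\qquad E\geqslant\frac14[v]^2-C\log Y.
\end{equation}
Moreover, there is $C_0=C_0(M,g_0,f)>0$ such that, for $t\geqslant s$,
\begin{equation}\label{growth}
Y(t)\leqslant\Big(Y(s)+\sqrt{\max\{E(s),0\}}\Big)e^{C_0(t-s)}.
\end{equation}
\end{proposition}

\begin{proof}
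By \eqref{div} we have $\|\rho\|_{H^{1-m}}\leqslant CY$. So \eqref{log} with $R=Y$ gives the first inequality in \eqref{basic}. Consequently
\begin{equation}\label{mean}
0\leqslant-\overline v\leqslant\int\rho(v-\overline v)\leqslant C\sqrt{\log Y}\,[v].
\end{equation}
From the definition of $E$,
\begin{equation}\label{Elower}
E\geqslant\frac12[v]^2-C[v]+\beta\overline v-C.
\end{equation}
These two estimates give the second inequality in \eqref{basic}.

As $E$ decreases, it follows that $[v(t)]^2\leqslant4E(s)+C\log Y(t)$ for $t\geqslant s$. Lemma \ref{speed} with $X=X_l$ now yields
\[
\frac{dY}{dt}\leqslant C_0\Big(Y+\sqrt{\max\{E(s),0\}}\Big),
\]
which proves \eqref{growth}. Hence $Y$, $[v]$, and $\overline v$ are bounded on bounded time intervals. By Lemma \ref{continuation}, $T_{\max}=+\infty$.
\end{proof}

\subsection{The case of a negative eigenvalue}

\begin{proof}[Proof of Theorem \ref{main2}]
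Let $\varphi_0$ be an eigenfunction of $L$ with negative eigenvalue.

\medskip
\noindent\textbf{PART 1}. We prove (i). Put $\mathcal N(v)=\int(1+\rho)|v|$. We shall use the elementary inequality
\begin{equation}\label{elem}
(e^s-k)s\geqslant\tfrac14(1+e^s)|s|-C\qquad\text{for }s\in\mathbf R,\ \tfrac12\leqslant k\leqslant\tfrac32 .
\end{equation}

For large $\lambda$, let $\varphi_\lambda$ minimize the coercive function $\varphi\mapsto\int(e^{\lambda\varphi_0+\varphi}-\varphi)$ on $\ker L$, and put $v_\lambda=\lambda\varphi_0+\varphi_\lambda$. Then $\Pi e^{v_\lambda}=1$. In particular $\int e^{v_\lambda}=1$, and
\[
\int(e^{v_\lambda}-1)v_\lambda=\lambda\int(e^{v_\lambda}-1)\varphi_0\leqslant C\lambda .
\]
Together with \eqref{elem}, this shows that $v(0)=v_\lambda$ satisfies
\begin{equation}\label{opendata}
\|\Pi\rho(0)-1\|_{L^\infty}<\tfrac14,\qquad\mathcal N(v(0))<C\lambda,\qquad E(v(0))<-c\lambda^2,
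\end{equation}
with constants independent of $\lambda$. These conditions are open. Consider any solution satisfying them.

The function $\partial_t\Pi\rho=\Pi(b\rho-q)$ is uniformly bounded. So there is $\tau_0\in(0,1)$, independent of $\lambda$, such that $\frac12\leqslant\Pi\rho\leqslant\frac32$ for $t<\tau_1:=\min\{\tau_0,T_{\max}\}$. By \eqref{Gform} we can fix $C'$ such that $\Psi=\int\rho G\rho+C'$ is comparable to $\|\rho\|_{H^{-m}}^2\geqslant1$. For $t<\tau_1$, \eqref{eq} and \eqref{elem} give
\[
\frac12\frac{d\Psi}{dt}=-\int(\rho-\Pi\rho)v+\int(b\rho-q)G\rho\leqslant-\frac14\mathcal N+C\Psi .
\]
By \eqref{dual} we have $\Psi(0)\leqslant C\lambda$. Hence
\begin{equation}\label{intN}
\int_0^{\tau_1}\mathcal N\,dt\leqslant C\lambda .
\end{equation}
On the other hand, for large $\lambda$,
\[
\frac d{dt}\int\rho v=-\int vLv+\int(b\rho-q)v\geqslant-2E-C\mathcal N-C\geqslant c\lambda^2-C\mathcal N .
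\]
Thus $\mathcal N\geqslant\int\rho v\geqslant c\lambda^2t-C\lambda$ on $[0,\tau_1)$. Inserting this into \eqref{intN} gives $\lambda^2\tau_1^2\leqslant C\lambda$. For large $\lambda$ we conclude that $T_{\max}=\tau_1\leqslant C\lambda^{-1/2}$.

\medskip
\noindent\textbf{PART 2}. We prove (ii). Now $b=\beta\geqslant0$. For two global solutions $v_1,v_2$, put $\Theta=\int(\rho_1-\rho_2)G(\rho_1-\rho_2)$. By \eqref{eq} and \eqref{Gform},
\begin{equation}\label{theta}
\frac{d\Theta}{dt}=2\beta\Theta-2\int(\rho_1-\rho_2)(v_1-v_2)\leqslant2\beta\Theta,\qquad\Theta\geqslant-C\|\rho_1-\rho_2\|_{L^1}^2 .
\end{equation}
So $\Theta(0)\geqslant-Ce^{-2\beta t}\|\rho_1(t)-\rho_2(t)\|_{L^1}^2$ for all $t$. We claim that $\Theta(0)\geqslant0$.

This is clear if $\beta>0$. If $\beta=0$, there is a stationary solution $v_*=-Gq+\text{const}$. Applying \eqref{theta} to $v_i$ and $v_*$, and using Pinsker's inequality, we obtain
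\[
\int_0^\infty\|\rho_i-\rho_*\|_{L^1}^2\,dt\leqslant\int_0^\infty\!\!\int(\rho_i-\rho_*)(v_i-v_*)\,dt<+\infty .
\]
Hence $\|\rho_1-\rho_2\|_{L^1}\to0$ along a sequence of times, and the claim follows.

The inequality $\Theta(0)\geqslant0$ extends to any two elements of the closure of the set of initial densities of global solutions. It fails for the pair $\rho$, $\rho+s\varphi_0$ when $s\neq0$. Since $\int\varphi_0=0$, this closure has empty interior.
\end{proof}

\subsection{The case of a non-trivial kernel}

\begin{proof}[Proof of Theorem \ref{main1}]
Condition \eqref{K} holds for constant $\varphi$. In view of Theorem \ref{main2}(i) and Proposition \ref{global}, we may therefore assume that $L\geqslant0$, that $\ker L$ contains a non-constant function, and that $f=1$. Then $b=\beta$.

For non-constant $\varphi\in\ker L$, put $y_\varphi(t)=\max\varphi-\int\rho\varphi$, which is positive. As in \cite{FR12}, testing \eqref{eq} with $\varphi$ gives a closed equation, namely
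\begin{equation}\label{moment}
y_\varphi'=\beta y_\varphi+\Big(\int q\varphi-\beta\max\varphi\Big).
\end{equation}
If \eqref{K} fails for $\varphi$, the bracket is negative. Choose $\rho(0)$ concentrated near a maximum point of $\varphi$, so that $y_\varphi(0)$ is small. The solution of \eqref{moment} then reaches zero in finite time, and so $T_{\max}<+\infty$.

Conversely, assume \eqref{K}. Adding the inequalities for $\varphi$ and $-\varphi$ shows that $\beta\leqslant0$. Suppose that some solution has $T_{\max}<+\infty$; constants may now depend on it. By \eqref{moment} and the finite dimension of $\ker L$,
\begin{equation}\label{momentlower}
y_\varphi(t)\geqslant e^{\beta t}y_\varphi(0)\geqslant c\osc\varphi\qquad\text{for all }\varphi\in\ker L,\ t<T_{\max}.
\end{equation}

Fix $t$, write $v=h+\varphi$ with $\varphi=\Pi v$, and put $\ell=\log(e+\osc\varphi)$. We have $\varphi\geqslant\max\varphi-1$ on a ball of radius $ce^{-\ell}$. Let $\psi$ be the uniform probability density on this ball. Then $\int\psi v\leqslant C\ell$ by \eqref{entropy}, and $|\int\psi h|\leqslant C\sqrt\ell\,[v]$ by \eqref{dual}. Hence
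\[
\max\varphi\leqslant C\ell+C\sqrt\ell\,[v].
\]
Using \eqref{K} and $\beta\leqslant0$, we get
\[
E(0)\geqslant\tfrac12[v]^2-C[v]+\beta\max\varphi\geqslant\tfrac14[v]^2-C\ell .
\]
Thus $[v]^2\leqslant C\ell$ and $\max\varphi\leqslant C\ell$. Next, \eqref{entropy} and \eqref{trudinger} give
\[
-\int\rho\varphi=\int\rho h-\int\rho v\leqslant\log\int e^h\leqslant C\ell .
\]
By \eqref{momentlower}, it follows that $\osc\varphi\leqslant C\log(e+\osc\varphi)$. So $\ell$ is bounded. The preceding inequalities then bound $[v]$ and $\varphi$, and hence $\|v\|_{H^m}$. This contradicts Lemma \ref{continuation}.
\end{proof}

\subsection{The case of a sign-changing function}\label{subsecNZ}

\begin{proof}[Proof of Theorem \ref{main3}]
Constants may depend on the initial metric. The flow \eqref{flowNZ} preserves the identity $\int f\rho=\kappa$, so \eqref{dE} remains true. Lemma \ref{continuation} also remains true. Indeed, the last term in \eqref{dI} vanishes, and $\alpha$ is a constant multiple of $\int(vLf+qf)/\int f^2\rho$, which is controlled by $\|v\|_{H^m}$.

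The volume $V=\int\rho$ now varies. It satisfies
\[
V\geqslant\kappa/\max f>0,\qquad V'=\beta(\alpha-1),\qquad|V'|\leqslant\sqrt{VI}.
\]
Put $y=\log(Y+V)$. Lemma \ref{interp} gives $\|\rho\|_{H^{1-m}}\leqslant Ce^y$ and $\|\rho/V\|_{H^{-m}}^2\leqslant Cy$. As in \eqref{mean},
\[
0\leqslant\log V-\overline v\leqslant C\sqrt y\,[v].
\]
Since $\beta>0$, it follows that $E\geqslant\frac14[v]^2-Cy$. Hence
\[
[v(t)]^2+\int_0^tI\,ds\leqslant Cy(t).
\]
Lemma \ref{speed} now gives $y'\leqslant C(1+|\alpha|)\leqslant C(1+\sqrt{VI})$.

Suppose that $T_{\max}<+\infty$, and let $t_0=T_{\max}-\tau$ with $\tau>0$ small. For $t\in[t_0,T_{\max})$ put $J=\int_{t_0}^t\sqrt I\,ds$. Then $J^2\leqslant C\tau y(t)$, and $\sqrt V\leqslant\sqrt{V(t_0)}+J$ on $[t_0,t]$. Therefore
\[
y(t)\leqslant y(t_0)+C\tau+C\big(\sqrt{V(t_0)}+J\big)J\leqslant y(t_0)+C\tau+CV(t_0)+C\tau y(t),
\]
with $C$ independent of $\tau$. Taking $C\tau\leqslant\frac12$ shows that $y$ is bounded. So $\|v\|_{H^m}$ is bounded, which contradicts Lemma \ref{continuation}.
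\end{proof}

\section{Bubbling along the flow}

In this section we prove Theorems \ref{main4} and \ref{main5}. We assume \eqref{P} and $f>0$. In view of Theorem \ref{Brendle}, we also assume $\beta>0$.

\subsection{Blow-up analysis for almost stationary metrics}

The next lemma is the quantization theorem of \cite{DR,Mal,Mar} with an error term; for $n=4$, compare \cite{FR18}. We give a proof in the form needed here.

It uses the classification theorem of Chen--Li, Lin, and Wei--Xu \cite{CL,Lin,WX}: if $(-\Delta)^mU=(n-1)!\,e^{nU}$ on $\mathbf R^n$, $e^{nU}\in L^1$, and $U=o(|z|^2)$, then $U=\log\frac{2\lambda}{1+\lambda^2|z-z_0|^2}$ for some $\lambda>0$ and $z_0\in\mathbf R^n$.

\begin{lemma}\label{quantization}
Let $v_j$ be smooth functions with $\int e^{v_j}=1$ and $I(v_j)\to0$. After passing to a subsequence, either $v_j$ converges in $H^n$, or $\beta=2nN$ for an integer $N\geqslant1$ and the functions $v_j/n$ split into $N$ round spheres as in Theorem \ref{main4}{\rm(b)}.
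\end{lemma}

\begin{proof}
Write $\nu_j=Lv_j+q=b_j\rho_j+\xi_j$. Then $\|\xi_j\|_{L^1}^2\leqslant\int\xi_j^2/\rho_j\to0$, and
\begin{equation}\label{rep}
v_j=\overline v_j-Gq+G\nu_j .
\end{equation}
We pass to subsequences freely, so that $b_j$ converges to a positive multiple of $f$.

If $\max v_j$ is bounded, then $\xi_j\to0$ in $L^2$ and $v_j-\overline v_j$ is bounded in $H^n$. The volume constraint bounds $\overline v_j$. So $v_j$ converges uniformly, and then in $H^n$ by the equation. Assume from now on that $\max v_j\to+\infty$.

\medskip
\noindent\textbf{Step 1}. We extract the spheres. Let $x_j^{(1)}$ be a maximum point of $\rho_j$. Given $x_j^{(1)},\dots,x_j^{(l)}$, let $d_j(x)$ be the distance from $x$ to these points. If $\max d_j^n\rho_j\to+\infty$ along a subsequence, let $x_j^{(l+1)}$ be a maximum point of $d_j^n\rho_j$. Put
\[
r_j^{(i)}=\rho_j(x_j^{(i)})^{-1/n},\qquad\widehat v_j(z)=v_j\big(\exp_{x_j^{(i)}}(r_j^{(i)}z)\big)+n\log r_j^{(i)}.
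\]
By construction $r_j^{(i)}\to0$, $\widehat v_j(0)=0$, and $\widehat v_j\leqslant o(1)$ on compact sets. For $i<l$ we have $d(x_j^{(i)},x_j^{(l)})/r_j^{(l)}\to+\infty$. The same holds with $r_j^{(i)}$ in the denominator, since otherwise the upper bound near $x_j^{(i)}$ would bound $d(x_j^{(i)},x_j^{(l)})^n\rho_j(x_j^{(l)})$.

By \eqref{green} and \eqref{rep}, $\int_{B_s(x)}|\nabla v_j|\leqslant Cs^{n-1}$ for all $x$ and $s$. So for each unit ball of $\mathbf R^n$ and all large $j$, the integral of $|\nabla\widehat v_j|$ over the ball is at most a fixed constant. The rescaled errors tend to zero in $L^2_{\rm loc}$. By interior elliptic estimates, $\widehat v_j$ converges locally uniformly to a solution of
\[
\frac2\Lambda(-\Delta)^m\widehat v=\widehat b\,e^{\widehat v},\qquad\widehat v\leqslant0,\qquad\int_{\mathbf R^n}e^{\widehat v}\,dz\leqslant1,
\]
where $\widehat b>0$ is a constant. The same estimates on unit balls show that $\nabla\widehat v$ is bounded. By the classification theorem, $\widehat v/n$ defines a round sphere and $\widehat b\int_{\mathbf R^n}e^{\widehat v}\,dz=2n$.

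Since $\int b_j\rho_j=\beta$, the selection stops after $N\leqslant\beta/(2n)$ steps. At that stage $d_j^n\rho_j\leqslant C$ on $M$.

\medskip
\noindent\textbf{Step 2}. We show that no volume remains. Drop the index $j$. Let $x\in M$, let $x^{(i)}$ be the nearest selected point, and suppose that $D=d(x,x^{(i)})\geqslant r=r^{(i)}$. Put $s(y)=d(y,x^{(i)})$. By \eqref{green},
\[
\Big|G(x^{(i)},y)-G(x,y)-\log\frac{D+s(y)}{r+s(y)}\Big|\leqslant C+\log^+\frac D{2d(x,y)}+\log^+\frac r{s(y)}.
\]
We have $\rho\leqslant CD^{-n}$ on $B_{D/2}(x)$, $\rho\leqslant Cr^{-n}$ on $B_r(x^{(i)})$, and $\int\nu^2/\rho\leqslant C$. By the Cauchy--Schwarz inequality, the right side has bounded integral against $|\nu|$. Therefore
\[
v(x)-v(x^{(i)})\leqslant C-\int\log\frac{D+s}{r+s}\,(b\rho+\xi).
\]
The logarithm lies between $0$ and $\log(D/r)$. On $B_{R_0r}(x^{(i)})$ it is at least $\log(D/r)-\log(1+R_0)$. Fix $R_0$ so that the integral of $b\rho$ over this ball exceeds $7n/4$ for large $j$. Since $\|\xi\|_{L^1}\to0$, we obtain
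\[
\rho(x)\leqslant Cr^{-n}(r/D)^{3n/2}.
\]
So the integral of $\rho$ outside $\bigcup_iB_{Rr^{(i)}}(x^{(i)})$ is at most $CR^{-n/2}$ for $R\geqslant1$. Letting $j\to+\infty$ and then $R\to+\infty$, we find that the spheres have total volume one and that $\beta=2nN$.
\end{proof}

\subsection{Concentration of volume}

We now study flow lines along which the energy decreases linearly. For a closed set $Z\subset M$, write $Z^r=\{x:d(x,Z)\leqslant r\}$.

\begin{proposition}\label{concentration}
Let $a,A>0$. There are $T_0,\eta>0$, depending only on $(M,g_0)$, $f$, $a$, and $A$, with the following property. Put $\delta(t)=e^{-\eta t}$. Let $T\geqslant T_0$, let $v$ be a solution on $[T,+\infty)$ with
\begin{equation}\label{H}
E(t)\leqslant-at\quad\text{and}\quad\log Y(t)\leqslant At\qquad\text{for all }t\geqslant T,
\end{equation}
and define $S$ by \eqref{defS}. Then:
\begin{enumerate}[label=\rm(\roman*)]
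\item We have $1\leqslant\#S<\beta/(2n)$, and {\rm(c2)} and {\rm(c3)} hold.
\item If $Z$ is closed and $\|\rho(T)\|_{L^2(M\setminus Z)}\leqslant1$, then $S\subset Z^{6\delta(T)}$.
\item For each neighborhood $U$ of $S$, there are arbitrarily large times $t$ and closed sets $Z$ with $\|\rho(t)\|_{L^2(M\setminus Z)}\leqslant\frac12$ and $Z^{6\delta(t)}\subset U$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $a_1=a/(2\beta)$. By \eqref{basic}, \eqref{Elower}, and \eqref{dE}, if $T_0$ is large then
\begin{equation}\label{linear}
[v]^2+\|\rho\|_{H^{-m}}^2\leqslant C_1t,\qquad\overline v\leqslant-a_1t,\qquad\int_t^{2t}I\,ds\leqslant C_1t
\end{equation}
for $t\geqslant T$. We shall choose a constant $\epsilon$ in Step 1, then $K$, $\gamma$, and $\eta$ in Step 2, and $T_0$ last.

\medskip
\noindent\textbf{Step 1}. We show that empty regions stay empty. Precisely, there is $\epsilon\in(0,1)$ such that, if $t\geqslant T$, $Z$ is closed, $\|\rho(t)\|_{L^2(M\setminus Z)}\leqslant1$, and $e^{-\epsilon t}\leqslant\delta\leqslant1$, then
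\begin{equation}\label{vacuum}
\int_{M\setminus Z^\delta}\rho(s)\leqslant e^{-\epsilon s}\qquad\text{for }t\leqslant s\leqslant(1+\epsilon)t.
\end{equation}

Choose a smooth $\chi:M\to[0,1]$ with $\chi=0$ on $Z$, $\chi=1$ outside $Z^\delta$, and $\|\chi\|_{C^{2n}}\leqslant C\delta^{-2n}$. We apply Lemma \ref{speed} to $X=\chi X_l$. At time $t$ we have $\|\Div(\chi\rho X_l)\|_*\leqslant C\|\chi\rho\|_{L^2}\leqslant C$. By Gronwall's inequality, \eqref{linear}, and \eqref{div},
\[
\|\chi\rho(s)\|_{H^{1-m}}\leqslant Ce^{C\epsilon t}\big(1+\delta^{-2n}t^{3/2}\big)\leqslant e^{C_2\epsilon t}.
\]
Here $C_2$ is independent of $\epsilon$, provided that $T_0$ is large in terms of $\epsilon$.

Put $\omega=\int\chi\rho(s)$. Using \eqref{log} with $R=e^{(C_2+2)\epsilon t}$, we find at time $s$ that
\[
\int\chi\rho(v-\overline v)\leqslant C[v]\,\|\chi\rho\|_{H^{-m}}\leqslant C_3\sqrt\epsilon\,t\,\omega+C_3\sqrt t\,e^{-2\epsilon t},
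\]
with $C_3$ independent of $\epsilon$. On the other hand, $e^v(v-k)\geqslant-e^k$ for every real $k$. Taking $k=\overline v/2$ gives
\[
\int\chi\rho(v-\overline v)\geqslant-\frac{\overline v}2\,\omega-e^{\overline v/2}\geqslant\frac{a_1t}2\,\omega-e^{-a_1t/2}.
\]
Fix $\epsilon\in(0,1)$ with $C_3\sqrt\epsilon\leqslant a_1/4$ and $\epsilon\leqslant a_1/4$. The two estimates give $a_1t\omega/4\leqslant(C_3\sqrt t+1)e^{-2\epsilon t}$. For large $T_0$ it follows that $\omega\leqslant e^{-2\epsilon t}\leqslant e^{-\epsilon s}$, which proves \eqref{vacuum}.

\medskip
\noindent\textbf{Step 2}. We recover the hypothesis of Step 1 at suitable later times. Put $K=2C_1/\epsilon$. By \eqref{linear}, there are times $t_0=T<t_1<t_2<\cdots$ with
\[
(1+\epsilon/2)t_j\leqslant t_{j+1}\leqslant(1+\epsilon)t_j,\qquad I(t_{j+1})\leqslant K.
\]
Let $K_1$ be the sum of $\sqrt K$ and the uniform bound for $b$. Define
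\[
\gamma=(2K_1)^{-2},\qquad\eta=\min\Big\{\epsilon,\frac{a_1}{2K_1+n}\Big\},\qquad\delta_j=\delta(t_j).
\]
For $j\geqslant1$ consider the closed set
\[
Z_j=\Big\{x\in M:\int_{B_{2\delta_j}(x)}\rho(t_j)\geqslant\gamma\Big\}.
\]
We claim that
\begin{equation}\label{L2}
\|\rho(t_j)\|_{L^2(M\setminus Z_j)}\leqslant\tfrac12 .
\end{equation}

At time $t_j$, the function $\nu=Lv+q=(b-v_t)\rho$ satisfies $\int_\Omega|\nu|\leqslant K_1(\int_\Omega\rho)^{1/2}$ for each measurable $\Omega$. Let $x\notin Z_j$ and $B=B_{2\delta_j}(x)$. Then $\int_B|\nu|\leqslant\frac12$ and $\int|\nu|\leqslant K_1$. By Green's representation and \eqref{green}, for $y\in B_{\delta_j}(x)$,
\[
v(y)\leqslant\overline v+C+K_1\log\frac1{\delta_j}+\int_B\log\frac1{d(y,z)}\,|\nu(z)|\,d\mu_{g_0}(z).
\]
By Jensen's inequality, the exponential of twice the last term is at most an average of $d(y,z)^{-1}$ over $z\in B$, with a weight independent of $y$. Its integral in $y$ is therefore bounded. Hence
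\[
\int_{B_{\delta_j}(x)}\rho^2\leqslant Ce^{-2a_1t_j}\delta_j^{-2K_1}.
\]
At most $C\delta_j^{-n}$ such balls are needed to cover $M\setminus Z_j$. By the choice of $\eta$, we get $\int_{M\setminus Z_j}\rho^2\leqslant Ce^{-a_1t_j}$. This proves \eqref{L2} for large $T_0$.

\medskip
\noindent\textbf{Step 3}. We identify $S$. Let $Z_0$ be any set as in (ii), for instance $M$. By \eqref{vacuum} and \eqref{L2},
\begin{equation}\label{iterate}
\int_{M\setminus Z_j^{\delta_j}}\rho(s)\leqslant e^{-\epsilon s}\qquad\text{for }t_j\leqslant s\leqslant t_{j+1},\ j\geqslant0.
\end{equation}
In particular each $Z_j$ is non-empty. For large $T_0$ we have $e^{-\epsilon T}<\gamma$ and $\delta_{j+1}\leqslant\delta_j/2$. If $x\in Z_{j+1}$, then $B_{2\delta_{j+1}}(x)$ must meet $Z_j^{\delta_j}$, so $d(x,Z_j)\leqslant2\delta_j$. Consequently the compact sets $F_j=Z_j^{6\delta_j}$ decrease. Let $F\ne\emptyset$ be their intersection.

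Each neighborhood $U$ of $F$ contains $F_j$ for large $j$. By \eqref{iterate}, $\int_{M\setminus U}\rho(s)\leqslant e^{-\epsilon s}$ for large $s$. On the other hand,
\begin{equation}\label{masses}
\int_{B_{8\delta_j}(p)}\rho(t_j)\geqslant\gamma\qquad\text{for }p\in F,\ j\geqslant1.
\end{equation}
Thus $F=S$ and $\#S\leqslant1/\gamma$. This also proves (c2), (ii), and (iii).

For $j\geqslant1$, a maximal $4\delta_j$-separated subset of $Z_j$ has at most $1/\gamma$ points. So $Z_j^{\delta_j}$ is covered by at most $1/\gamma$ balls of radius $5\delta_j$. Together with \eqref{iterate}, this gives the first half of (c3). By \eqref{adams} and \eqref{linear} we have $\int\rho^2\leqslant e^{Ct}$, and the Cauchy--Schwarz inequality gives the second half.

\medskip
\noindent\textbf{Step 4}. We count the points. Let $S=\{p_1,\dots,p_N\}$, and fix $r$ so that the balls $B_{2r}(p_i)$ are disjoint. Constants may now depend on $r$. At time $t_j$, with $j$ large, let $\psi_i$ be the probability density proportional to $\rho\mathbf 1_{B_r(p_i)}$.

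Apply \eqref{entropy} and \eqref{adams} to $\psi_i$ and $h=2nG\psi_i$. In view of \eqref{masses}, this gives
\[
n\|\psi_i\|_*^2\leqslant\int\psi_i\log\psi_i+C\leqslant\int\psi_iv+C.
\]
The terms $\int\psi_iG\psi_l$ with $i\ne l$ are bounded. So $\psi=\frac1N\sum_i\psi_i$ satisfies
\[
nN\|\psi\|_*^2\leqslant\int\psi v+C\leqslant\overline v+[v]\,\|\psi\|_*+C.
\]
Hence $-\overline v\leqslant[v]^2/(4nN)+C$, and \eqref{Elower} gives
\[
E(t_j)\geqslant\Big(\frac12-\frac\beta{4nN}\Big)[v]^2-C[v]-C.
\]
If $\beta\leqslant2nN$, then $E(t_j)\geqslant-C\sqrt{t_j}$ by \eqref{linear}. This contradicts \eqref{H}. Therefore $N<\beta/(2n)$.
\end{proof}

\subsection{The three alternatives}

\begin{proof}[Proof of Theorem \ref{main4}]
The alternatives exclude each other. If $\liminf_{t\to+\infty}I(t)>0$, then \eqref{dE} and \eqref{growth} show that \eqref{H} holds for some $a,A>0$ and all large $T$. Property (c1) follows from \eqref{H} and \eqref{basic}. The rest of (c) is Proposition \ref{concentration}(i).

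Otherwise $I(t_j)\to0$ for some $t_j\to+\infty$. By Lemma \ref{quantization}, either (b) holds, or a subsequence of $v(t_j)$ converges in $H^n$ to a smooth critical point $v_\infty$ of $E$. In the second case $E(t)\searrow E(v_\infty)$, and we deduce (a) by Simon's method \cite{Sim}.

By \eqref{trudinger}, the functional $E$ is real analytic on $H^m$. Its Hessian at $v_\infty$ is a compact perturbation of $L:H^m\to H^{-m}$, so it is Fredholm of index zero. The \L ojasiewicz--Simon inequality for such functionals \cite{FM} provides $\theta\in(0,\frac12]$ and $\delta>0$ with
\[
|E(v)-E(v_\infty)|^{1-\theta}\leqslant C\|Lv+q-b\rho\|_{H^{-m}}\qquad\text{whenever }\|v-v_\infty\|_{H^m}\leqslant\delta .
\]
Let $[t_j,t_j')$ be the maximal interval on which $\|v-v_\infty\|_{H^m}<\delta$. By Lemma \ref{continuation}, $v$ is bounded in $H^n$ on this interval, uniformly in $j$. Hence $-\frac d{dt}(E-E(v_\infty))^\theta\geqslant c\|v_t\|_{L^2}$ there, unless the solution has become stationary. It follows that
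\[
\int_{t_j}^{t_j'}\|v_t\|_{L^2}\,dt\leqslant C\big(E(t_j)-E(v_\infty)\big)^\theta\to0 .
\]
By interpolation, $\sup_{[t_j,t_j')}\|v-v_\infty\|_{H^m}\to0$. So $t_j'=+\infty$ for large $j$, and $v(t)\to v_\infty$ in $H^m$. The convergence is smooth by Lemma \ref{continuation}.
\end{proof}

\subsection{Location of the bubbles}

\begin{proof}[Proof of Theorem \ref{main5}]
Since $\beta/(2n)$ is not an integer, Lemma \ref{quantization} provides $a_0>0$ such that $I(v)\geqslant a_0$ whenever $\int e^v=1$ and $E(v)\leqslant-1/a_0$. With \eqref{dE} and \eqref{growth}, this has the following consequence:
\begin{itemize}
\item[$(*)$] Let $a\leqslant a_0$, $A\geqslant C_0$, and $aT\geqslant1/a_0$. If the two inequalities in \eqref{H} hold at time $T$, then they hold for all $t\geqslant T$.
\end{itemize}

\medskip
\noindent\textbf{PART 1}. We prove (i). A solution is of type (c) exactly when $E(t)<-1/a_0$ for some $t$. This is an open condition on the initial metric.

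Let $v$ be such a solution, and let $U$ be a neighborhood of its bubbling set. With $a=a_0/2$ and $A=2C_0$, the inequalities in \eqref{H} are strict for all large times. Choose a large time $t$ and a set $Z$ as in Proposition \ref{concentration}(iii). By continuous dependence, each solution with nearby initial metric satisfies the same strict inequalities at time $t$, together with $\|\rho(t)\|_{L^2(M\setminus Z)}\leqslant1$. By $(*)$ and Proposition \ref{concentration}(ii) with $T=t$, its bubbling set lies in $Z^{6\delta(t)}\subset U$.

\medskip
\noindent\textbf{PART 2}. We prove (ii). Let $p_1,\dots,p_N$ be distinct, with $2nN<\beta$. Take $r>0$ so small that $2r$ is less than the injectivity radius and the closed balls $\overline B_{2r}(p_i)$ are disjoint. Let $T$ be large. Constants may depend on $r$, but not on $T$.

For $p\in M$, let $\psi_p\leqslant Ce^{nT}$ be a smooth probability density supported in $B_{e^{-T}}(p)$. Let $\chi_p$ be a cut-off function supported in $B_r(p)$ and equal to one on $B_{r/2}(p)$. We choose both continuously in $p$, and put $h_p=\chi_p\,G\psi_p$. By \eqref{green} and the smoothness of $G$ off the diagonal,
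\[
h_p=-\chi_p\log\big(e^{-T}+d(\cdot,p)\big)+O(1),\qquad Lh_p=\psi_p+O(1)
\]
uniformly on $M$. In particular $[h_p]^2=T+O(1)$.

For $s$ in the simplex $\Sigma=\{s\in[0,1]^N:\sum s_i=1\}$, define
\[
\widetilde v_s=2n\sum_{i=1}^N\frac{s_i}{\max_ls_l}\,h_{p_i},\qquad v_s=\widetilde v_s-\log\int e^{\widetilde v_s}.
\]
The functions $h_{p_i}$ have disjoint supports, and one of the coefficients equals $2n$. Hence $[v_s]^2\leqslant4n^2NT+C$ and $\int e^{\widetilde v_s}\geqslant ce^{nT}$. It follows that
\[
E(v_s)\leqslant-n(\beta-2nN)T+C,\qquad e^{v_s}\leqslant Ce^{nT},\qquad Y(v_s)\leqslant Ce^{nT}.
\]
Moreover $e^{v_s}\leqslant Ce^{-nT}$ outside $Z=\bigcup_{s_i>0}\overline B_r(p_i)$.

Since the flow is autonomous, we may start it from $v_s$ at time $T$. Take $a=\min\{a_0,n(\beta-2nN)/2\}$ and $A=\max\{C_0,n+1\}$, and fix $T$ large. By $(*)$ and Proposition \ref{concentration}(ii), the solution is of type (c), and its bubbling set satisfies
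\begin{equation}\label{cover}
\emptyset\ne S(v_s)\subset\bigcup_{s_i>0}\overline B_{2r}(p_i)\qquad\text{for all }s\in\Sigma .
\end{equation}
By Part 1, the sets
\[
\Sigma_i=\{s\in\Sigma:S(v_s)\cap\overline B_{2r}(p_i)\ne\emptyset\}
\]
are closed. By \eqref{cover}, each $s\in\Sigma$ lies in some $\Sigma_i$ with $s_i>0$. The Knaster--Kuratowski--Mazurkiewicz lemma \cite{KKM} states that closed sets with this property have a common point $s$. For this $s$, the Hausdorff distance between $S(v_s)$ and $\{p_1,\dots,p_N\}$ is at most $2r$. If $N$ is the largest integer below $\kappa/\Lambda$, then $S(v_s)$ has exactly $N$ points.

\medskip
\noindent\textbf{PART 3}. We prove (iii). If $\kappa<2\Lambda$, each bubbling set is a single point. The construction in Part 2 with $N=1$ is uniform in $p_1\in M$. It defines a map $M\to M$ that sends $p_1$ to the resulting bubbling point. This map is continuous by Part 1, and it moves each point by at most $2r$. So it is homotopic to the identity, has non-zero degree modulo two, and is surjective.
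\end{proof}

\end{document}
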